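\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\pform}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Split products of quaternions\\ and the class of a classifying stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
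\maketitle

\begin{abstract}
Families of quaternion algebras in which prescribed tensor products split
come from torsors under connected semisimple groups. The invariant $e_3$ of
Pfister involutions provides these groups with a large supply of
cohomological invariants. This is used to find a connected semisimple group
$G$ over $\C$ for which the class of $BG$ in the Grothendieck ring of stacks
is not the inverse of the class of $G$. Moreover, the motive of $BG$ is not
mixed Tate.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Tensor products of quaternion algebras with involution are the natural
counterpart of Pfister forms. Bayer-Fluckiger, Parimala and
Qu\'eguiner-Mathieu~\cite{BPQ} asked how far this analogy goes, and attached
a cohomological invariant $e_r$ to Pfister involutions of degree $2^r$.
Their structural questions have since been answered. A split product is
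adjoint to a Pfister form~\cite{Bec}, hyperbolicity is detected by generic
splitting~\cite{Kar}, and a Pfister involution need not be a
product~\cite{QT2}.

This paper pursues the cohomological side of their work. Instead of a
single product, we consider a family of quaternion algebras in which many
triple products split. Such families come from torsors under a connected
semisimple group $G$, and each split product gives an invariant $e_3$ of
$G$. These invariants turn out to be so numerous that they affect the
geometry of the classifying stack $BG$.

It is a well-known problem whether the formula $\{BG\}=\{G\}^{-1}$ holds in
the Grothendieck ring of stacks for every connected linear algebraic group
over $\C$. A related question is whether the motive of $BG$ is always mixed
Tate. We answer both in the negative. The group may be taken to be a quotient
of $\SL_2^{255}$ by a central subgroup of order $2^8$. The statement, and a
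survey of earlier work, are given in \S2.2.

The proof compares two numbers. In \S3, we use the invariants $e_3$ to show
that many classes in $H^4(BG)$ do not extend to a smooth compactification.
In \S4, we show that commuting triples in $G$ are unable to make up for this
loss. We do not decide whether $BG$ is stably rational, and the method does
not give an example with $G$ simple.

\section{Notations}

Unless otherwise stated, varieties are over $\C$ and fields contain $\C$.
We write $\ell(A)=\log_2|A|$ for a finite abelian $2$-group $A$, and
$\Lambda=\Z/2^N$, where $N$ will be chosen large.

\subsection{Quadratic forms and cohomology}

We let $H^i(K)$ be the Galois cohomology of $K$ with coefficients in $\Z/2$,
and $e_i:I^i(K)\to H^i(K)$, $i\le 3$, the usual invariants of quadratic
forms. The norm form of a quaternion algebra $Q=(a,b)$ is
$n_Q=\pform{a,b}$. Since $-1$ is a square, the Witt ring is killed by $2$.
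For $q\in I^3(\kappa((t)))$, the residue of $e_3(q)$ is the invariant $e_2$
of the second residue form of $q$.

Let $W$ be a smooth variety. We denote by $\cH^i(A)$ the Zariski sheaf
associated to singular cohomology with coefficients in $A$. The sheaves
$\cH^i(\Z)$ are torsion free (\cite{CTV}, Th\'eor\`eme 3.1), so that
\[
0\to\cH^i(\Z)\xrightarrow{2}\cH^i(\Z)\to\cH^i(\Z/2)\to0
\]
is exact. The Bloch--Ogus spectral sequence~\cite{BO} embeds
$H^1(W,\cH^2(\Z))$ in $H^3(W,\Z)$. It also embeds $H^1(W,\cH^3(\Z))$ in the
quotient of $H^4(W,\Z)$ by the algebraic classes. Hence, as in~\cite{CTV},
the connecting maps give natural homomorphisms
\[
\theta_2:H^0(W,\cH^2(\Z/2))\to H^3(W,\Z),\qquad
\theta_3:H^0(W,\cH^3(\Z/2))\to H^4(W,\Z)/\mathrm{alg}.
\]
If $H^2(W,\Z)$ is finite, then $\theta_2$ is injective. Indeed, this finite
group surjects onto the torsion free group $H^0(W,\cH^2(\Z))$, which is
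therefore zero.

Let $t$ be the coordinate on $\Gm$, and let
$\partial:H^i(\Gm\times W)\to H^{i-1}(W)$ be the K\"unneth projection. It
kills algebraic classes. Any $\xi\in H^0(\Gm\times W,\cH^3(\Z/2))$ may be
written $\xi'+(t)\cup b$, where $\xi'$ and $b$ come from $W$. Since $(t)$ is
the reduction of a generator of $H^1(\Gm,\Z)$, we have
\begin{equation}\label{theta.eq}
\partial\,\theta_3(\xi)=\theta_2(b).
\end{equation}

\subsection{Weights}\label{weights.sec}

Let $X$ be a smooth projective compactification of the smooth
quasi-projective variety $W$, whose boundary $D$ has simple normal
crossings. We let $D^{(p)}$ be the disjoint union of the $p$-fold
intersections of components of $D$, with $D^{(0)}=X$. The weight spectral
sequence is
\[
E_1^{-p,q}=H^{q-2p}(D^{(p)},\Lambda)\Longrightarrow H^{q-p}(W,\Lambda),
\qquad d_r:E_r^{-p,q}\to E_r^{-p+r,\,q-r+1}.
\]
Its terms vanish unless $0\le 2p\le q$, and $E_\infty^{0,q}$ is the image of
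$H^q(X,\Lambda)$ in $H^q(W,\Lambda)$. We use the following properties.
\begin{enumerate}
\item[(W1)] From $E_2$ on, the spectral sequence does not depend on $X$. It
is contravariant in $W$, and unchanged if $W$ is replaced by a vector bundle
over $W$.
\item[(W2)] If $Y\subset W$ is smooth and closed of codimension $c$, there
is an exact sequence
\[
E_2^{-p,q-2c}(Y)\to E_2^{-p,q}(W)\to E_2^{-p,q}(W\setminus Y)\to
E_2^{-p+1,q-2c}(Y).
\]
It is natural for morphisms transversal to $Y$. The last map is called the
residue.
\item[(W3)] The spectral sequence of $\Gm\times W$ is the direct sum of that
of $W$ and of a shifted copy. The second projection
\[
\partial:E_r^{-p,q}(\Gm\times W)\to E_r^{-p+1,q-2}(W)
\]
is the residue along $\{0\}\times W$ for $r=2$, and is the K\"unneth
projection on the abutment. In particular,
$E_2^{-p,2p}(\Gm^s)=H^p(\Gm^s,\Lambda)$.
\end{enumerate}
These hold because the weight spectral sequence is functorial from $E_2$ on
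for geometric motives, and because $E_2$ is computed by the weight complex,
which is an exact functor (\cite{Bo1}, \cite{Bo2}; the construction goes
back to~\cite{GS}). One applies this to the Gysin triangle~\cite{Deg} and to
the decomposition $M(\Gm\times W)=M(W)\oplus M(W)(1)[1]$.

\subsection{Classifying spaces}\label{class.sec}

Let $H\subset\GL_n$ be a linear algebraic group. We let $\St$ be the variety
of injective linear maps $\C^n\to\C^M$, with $M$ large, and we put
$U_H=\St/H$. In the degrees we consider, the cohomology of $U_H$ is that of
$BH$. Moreover, $H^0(U_H,\cH^i(\Z/2))$ is the group of cohomological
invariants of $H$ of degree $i$ (\cite{GMS}, Part 1, Appendix C).

Let $E$ be an $H$-torsor over a smooth variety $W$. Then $(E\times\St)/H$
maps to $U_H$, and it is an open subset of a vector bundle over $W$, with
complement of large codimension. Hence any class $\alpha$ on $U_H$ has a
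pull-back $E^*\alpha$ on $W$, which depends only on the isomorphism class of
$E$. This applies to all the groups of \S1.1 and, by (W1) and (W2), to
$E_r^{-p,q}$ for $r\ge2$ and $q\le6$.

Commuting elements of finite order $g_1,\dots,g_s\in H$ define an $H$-torsor
$L(g_1,\dots,g_s)$ over $\Gm^s$, with monodromy $g_i$ around the $i$th
coordinate. Let $g\in H$ have finite order, and let $H'$ be a subgroup of
its centralizer $Z_H(g)$. The product map $\langle g\rangle\times H'\to H$
combines $L(g)$ with the universal $H'$-torsor into an $H$-torsor over
$\Gm\times U_{H'}$. We denote by $\partial_g\alpha$ the class on $U_{H'}$
obtained by pulling back $\alpha$ and applying $\partial$.

We need two more facts.
\begin{enumerate}
\item[(T1)] There is a finite subgroup $\Gamma\subset H$ such that, over any
field, every $H$-torsor is induced from a $\Gamma$-torsor (\cite{CGR},
Theorem 1.1).
\item[(T2)] Let $\mathcal O\supset\C$ be a henselian discrete valuation ring
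with uniformizer $t$, and let $\Gamma$ be a finite group. Every
$\Gamma$-torsor over the fraction field of $\mathcal O$ is obtained, for
some $g\in\Gamma$, by combining the pull-back of $L(g)$ along $t$ with a
$Z_\Gamma(g)$-torsor over $\mathcal O$.
\end{enumerate}
The second one holds because the absolute Galois group of the fraction field
is the product of $\widehat\Z$ and that of the residue field.

\section{Quaternionic families}

\subsection{The group $G$}

From now on, $V$ is a vector space of dimension $m$ over $\F_2$. We let
$P=V\setminus\{0\}$ and $k=|P|=2^m-1$.

\begin{defn}
A \emph{quaternionic family} over $K$ is a homomorphism $V\to\Br(K)$ which
maps each $p\in P$ to the class of a quaternion algebra $Q_p$, possibly
split.
\end{defn}

Thus $Q_p\otimes Q_{p'}\otimes Q_{p+p'}$ splits whenever $p\ne p'$. The
image of a family is a quaternionic subgroup in the sense of~\cite{QT1}.

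We embed the dual space $V^*$ in the centre $\mu_2^P$ of $\SL_2^P$ by
$x\mapsto((-1)^{x(p)})_{p\in P}$, and we let
\[
G=\SL_2^P/V^*.
\]
This group is connected and semisimple. Its centre is $Z=\mu_2^P/V^*$. The
character group of $Z$ is
\[
R=\Big\{S\subset P:\ \sum_{p\in S}p=0\Big\},
\]
a vector space of dimension $k-m$ under symmetric difference. The exact
sequence $1\to Z\to G\to\PGL_2^P\to1$ shows that every $G$-torsor over a
field defines a quaternionic family, and that every family arises in this
way.

We fix an embedding $G\subset\GL_n$ and a finite subgroup $\Gamma\subset G$
as in (T1). We write $U=U_G$, and we choose a compactification $X$ of $U$
with boundary $D$ as in \S\ref{weights.sec}.

\subsection{The class of $BG$}

Let $\LL$ be the class of the affine line. The Grothendieck ring of
algebraic stacks with affine stabilizers is obtained from that of varieties
by inverting $\LL$ and all the $\LL^i-1$~\cite{Ek1}. In this ring,
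$\{BH\}=\{\GL_n/H\}\,\{\GL_n\}^{-1}$ for any subgroup $H\subset\GL_n$.

For $H$ connected, the expected formula is $\{BH\}=\{H\}^{-1}$. It is true
for special groups, and it is true for all split connected groups after
passing to motives with rational coefficients~\cite{BD}. It has been proven
for $\PGL_2$ and $\PGL_3$~\cite{Ber}, for $\mathrm{SO}_n$~\cite{DY,TV}, and
for $G_2$, $\mathrm{Spin}_7$ and $\mathrm{Spin}_8$~\cite{PT}.

There are two kinds of negative results. Ekedahl~\cite{Ek2} showed that the
analogous formula $\{BH\}=1$ fails for finite groups with a non-trivial
unramified Brauer group. Totaro~\cite{To2} showed that the motive of $BH$ is
not mixed Tate for those groups. This obstruction vanishes for connected
groups, by a theorem of Bogomolov. On the other hand, Scavia~\cite{Sca}
found connected counterexamples over non-closed fields, which are non-split
tori. As far as we know, both questions were open for connected groups over
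$\C$. We prove the following.

\begin{theo}\label{main.thm}
Assume $m\ge8$, and let $G=\SL_2^P/V^*$.
\begin{enumerate}
\item[\rm(i)] Over any field of characteristic $0$, we have
$\{BG\}\ne\{G\}^{-1}$. Equivalently, $\{\GL_n\}\ne\{G\}\,\{\GL_n/G\}$, even
after inverting $\LL$ and all the $\LL^i-1$.
\item[\rm(ii)] Over $\C$, the motive of $\GL_n/G$ with integral coefficients
is not mixed Tate.
\end{enumerate}
\end{theo}

By (\cite{To2}, \S8), assertion (ii) means that the motive of $BG$ is not
mixed Tate.

Following Ekedahl's idea, we detect the failure through torsion in the
cohomology of smooth projective varieties. We let
\[
\beta(N)=\ell H^4(X,\Lambda)-\ell H^2(D^{(1)},\Lambda)+\ell H^0(D^{(2)},\Lambda).
\]
The following proposition will be proven in \S4.3.

\begin{propo}\label{key.prop}
For all large $N$, we have $\beta(N)\le Nk-\delta(m)$, where
\[
\delta(m)=2^m-1-\frac{m(m+9)}2-\binom{m+3}3 .
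\]
\end{propo}

One has $\delta(8)=255-68-165=22$. For $m\ge8$, each of the last two terms
less than doubles when $m$ increases by one, so $\delta(m)>0$.

\subsection{Proof of Theorem~\ref{main.thm}}

An equality of classes over a field of characteristic $0$ already holds over
a finitely generated subfield, which embeds in $\C$. Hence we may work over
$\C$.

For $Y$ smooth and projective, let $\pi(Y)=\sum_q\ell H^q(Y,\Lambda)\,T^q$.
By the blow-up formula and Bittner's presentation~\cite{Bit}, this defines
an additive map on the Grothendieck ring of varieties. It satisfies
$\pi(1)=N$ and $\pi(\LL a)=T^2\pi(a)$. Hence it extends to the Grothendieck
ring of stacks, with values in $\Q(T)$. Let $d=\dim U$. Since
$\{U\}=\sum_p(-1)^p\{D^{(p)}\}$, Poincar\'e duality shows that the
coefficient of $T^{2d-4}$ in $\pi(U)$ is $\beta(N)$.

The variety $U$ is a Zariski locally trivial bundle over a Grassmannian,
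with fibre $\GL_n/G$. The Bruhat decomposition gives
$\{G\}=(\LL^3-\LL)^k$. So the formula $\{BG\}=\{G\}^{-1}$ would imply
\[
\{U\}=\frac{\{\St\}}{\{G\}}
=\LL^{d}\,(1-\LL^{-2})^{-k}\prod_{i=0}^{n-1}(1-\LL^{i-M}).
\]
As $M$ is large, this would give $\beta(N)=Nk$, which contradicts
Proposition~\ref{key.prop}. This proves (i).

Assume now that the motive of $\GL_n/G$ is mixed Tate. The bundle $U$ is
trivial over each Schubert cell, so the motive of $U$ is mixed Tate as well.
Its weight complex is then homotopy equivalent to a complex of sums of Tate
motives. Hence $\beta(N)=Nb$ for an integer $b$ independent of $N$. Letting
$N$ grow, we see that $b$ is the Euler characteristic of the row $q=4$ of
the weight spectral sequence with rational coefficients. That spectral
sequence degenerates at $E_2$, by Deligne's theorem. Moreover,
$H^2(U,\Q)=H^3(U,\Q)=0$, and $H^4(U,\Q)=\Q^k$ is spanned by Chern classes.
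Hence $b=k$, and we reach the same contradiction. \qed

\section{Cohomological invariants}

\subsection{The invariant $e_3$ of a quaternionic family}

Let $S\in R$. For any quaternionic family, the form $\sum_{p\in S}n_{Q_p}$
lies in $I^2$ and has trivial Clifford invariant. Hence it lies in $I^3$.

\begin{defn}
We let $\xi_S$ be the invariant of $G$ defined by
$\xi_S=e_3\big(\sum_{p\in S}n_{Q_p}\big)$.
\end{defn}

The map $S\mapsto\xi_S$ is additive, since the Witt ring is killed by $2$.
For $m=3$ and $S=P$, we recover the invariant $f_3$ of~\cite{QT1}.

\begin{rema}
Let $S=\{p,p',p+p'\}$. By the common slot theorem, the three algebras may be
written $(a,b)$, $(a,c)$ and $(a,bc)$, and then $\xi_S=(a,b,c)$. Endow the
first two with their canonical involutions, and the third with an orthogonal
involution of discriminant $a$. Their product is adjoint to $\pform{a,b,c}$.
Thus $\xi_S$ is the invariant $e_3$ of a Pfister involution, as defined in
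(\cite{BPQ}, \S3.1). Since such triples span $R$, every $\xi_S$ is a sum of
invariants of this kind.
\end{rema}

All these invariants are ramified. Results of this type were used by
Merkurjev~\cite{Me} and Baek~\cite{Bae} to prove that the degree $3$
unramified cohomology of many classifying spaces vanishes. We give a direct
argument in our case.

\begin{propo}\label{ram.prop}
Let $S\in R$ be non-empty. There exist a field $\kappa$ and a quaternionic
family over $\kappa((t))$ for which $\xi_S$ has a non-zero residue.
\end{propo}

\begin{proof}
Pick $p_0\in S$ and $x\in V^*$ with $x(p_0)=1$. Let
$\kappa_1=\C(a_1,\dots,a_{m-1})$, and choose a homomorphism
$a:V\to\kappa_1^\times/\kappa_1^{\times2}$ with kernel $\{0,p_0\}$. Let
$\kappa_2$ be obtained from $\kappa_1$ by adjoining indeterminates $y$, $y'$
and $u_p$, for $p\in P\setminus\{p_0\}$. We put $Q=(y,y')$. Let $\kappa$ be
the function field of the product of the Severi--Brauer varieties of the
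algebras $Q\otimes(a(p),u_p)$.

By Amitsur's theorem, the kernel of $\Br(\kappa_2)\to\Br(\kappa)$ is
generated by the classes of these algebras. Any non-empty sum of them is
ramified along some $u_p=0$. Hence, for every $\eta\in\Br(\kappa_1)$, the
class $[Q]+\eta$ remains non-zero over $\kappa$: it is unramified along each
$u_p=0$, and ramified along $y=0$.

Consider the homomorphism $V\to\Br(\kappa((t)))$ given by
$p\mapsto(a(p),t)+x(p)[Q]$. It is a quaternionic family, with
\[
Q_{p_0}=Q,\qquad Q_p=(a(p),t\,u_p^{x(p)})\quad\text{for }p\ne p_0,
\]
where $x(p)$ is read as $0$ or $1$. The second residue form of
$\sum_{p\in S}n_{Q_p}$ is
\[
\sum_{p\in S\setminus\{p_0\}}\pform{a(p)}
+\sum_{p\in S\setminus\{p_0\}}\pform{a(p),u_p^{x(p)}}.
\]
The first sum lies in $I^2$ and is defined over $\kappa_1$. Its Clifford
invariant $\eta$ thus comes from $\Br(\kappa_1)$. The Clifford invariant of
the second sum is $\sum_{p\in S\setminus\{p_0\}}x(p)[Q]=[Q]$, because
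$\sum_{p\in S}x(p)=0$. So the residue of $\xi_S$ is $[Q]+\eta\ne0$.
\end{proof}

\begin{rema}
Let $S$ be the set of non-zero vectors of a $4$-dimensional subspace of $V$.
Then $\xi_S\ne0$ by the proposition. However, $\xi_S$ vanishes over
$\C((t_1))((t_2))((t_3))$. Indeed, the $2$-torsion of the Brauer group of
this field has order $8$, so each non-split algebra occurs an even number of
times among the $Q_p$, $p\in S$. Invariants which commuting triples cannot
see are the reason behind Theorem~\ref{main.thm}.
\end{rema}

\subsection{Integral cohomology}

Let $A=H^4(U,\Z)$. We identify $H^4(B\SL_2^P,\Z)$ with $\Z^P$, using the
second Chern classes of the standard representations.

\begin{lem}\label{int.lem}
\begin{enumerate}
\item[\rm(i)] The group $A$ embeds in $\Z^P$. The groups $\Z^P/A$ and
$H^5(U,\Z)$ are finite $2$-groups, and
\[
\ell(\Z^P/A)+\ell H^5(U,\Z)=m(m+3)/2.
\]
\item[\rm(ii)] The subgroup of algebraic classes in $A$ is $4\Z^P$.
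\end{enumerate}
\end{lem}

\begin{proof}
Consider the fibration $B\SL_2^P\to BG\to K(V^*,2)$. The base has
$H^4(K(V^*,2),\Z)=0$. Its $H^5$ is dual to Whitehead's quadratic functor of
$V^*$, which has order $4^m2^{m(m-1)/2}$. The Serre spectral sequence gives
an exact sequence
\[
0\to A\to\Z^P\to H^5(K(V^*,2),\Z)\to H^5(U,\Z)\to0,
\]
and this proves (i).

The group $CH^2(BG)$ is generated by Chern classes of representations
(\cite{To1}, \S3), and first Chern classes vanish. An irreducible
representation of $G$ has the form $\bigotimes_p\mathrm{Sym}^{n_p}$, where
the set of $p$ with $n_p$ odd belongs to $R$. The $p$-coordinate of its
second Chern class is
\[
\binom{n_p+2}3\prod_{p'\ne p}(n_{p'}+1).
\]
If $n_p$ is even, the binomial coefficient is divisible by $4$. If $n_p$ is
odd, then so are at least two other $n_{p'}$, and the product is divisible
by $4$. Conversely, the adjoint representations of the factors give all of
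$4\Z^P$.
\end{proof}

\subsection{Classes which extend to the compactification}

For $g\in\Gamma$, we have the map
$\partial_g:A\to H^3(U_{Z_\Gamma(g)},\Z)$ of \S\ref{class.sec}. Its target
is killed by $|\Gamma|$. We let $A_0$ be the subgroup of those $x\in A$ such
that $\partial_gx$ has odd order for every $g\in\Gamma$. It contains the
algebraic classes $4\Z^P$.

\begin{lem}\label{a0.lem}
We have $\ell(A_0/4\Z^P)\le2m$.
\end{lem}

\begin{proof}
The map $S\mapsto\theta_3(\xi_S)$ is a homomorphism $R\to A/4\Z^P$. Its
image lies in $2\Z^P/4\Z^P$.

Let $S\in R$ be non-empty. We lift the family of
Proposition~\ref{ram.prop} to a $G$-torsor over $\kappa((t))$, and apply
(T1) and (T2) to it. We get some $g\in\Gamma$ such that the pull-back of
$\xi_S$ to $\Gm\times U_{Z_\Gamma(g)}$ is $\xi'+(t)\cup b$, with $b\ne0$.
The group $H^2(U_{Z_\Gamma(g)},\Z)$ is finite, so $\theta_2(b)$ has order
$2$. By~\eqref{theta.eq}, it follows that
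$\theta_3(\xi_S)\notin A_0/4\Z^P$.

Hence $R$ embeds in the $k$-dimensional space $2\Z^P/4\Z^P$, and its image
meets $A_0/4\Z^P$ trivially. Since $\dim R=k-m$, the $2$-torsion subgroup of
$A_0/4\Z^P$ has dimension at most $m$. As $A_0/4\Z^P$ is killed by $4$, the
lemma follows.
\end{proof}

\begin{propo}\label{pure.prop}
For all large $N$, we have $\ell E_\infty^{0,4}(U)\le(N-2)k+m(m+7)/2$.
\end{propo}

\begin{proof}
Take $N\ge2$ such that $2^N$ is a multiple of the $2$-part of $|\Gamma|$.
There is an exact sequence
\[
0\to A/2^NA\to H^4(U,\Lambda)\to H^5(U,\Z).
\]
Let $x\in A$, and assume its reduction lies in $E_\infty^{0,4}(U)$. By (W1)
and (W3), the map $\partial_g$ sends $E_\infty^{0,4}$ to a term
$E_\infty^{1,2}$, which is zero. Hence $\partial_gx$ is divisible by $2^N$
for all $g\in\Gamma$, and so $x\in A_0$. We get
\begin{align*}
\ell E_\infty^{0,4}(U)&\le\ell(A_0/2^NA)+\ell H^5(U,\Z)\\
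&=Nk-2k+\ell(\Z^P/A)+\ell(A_0/4\Z^P)+\ell H^5(U,\Z),
\end{align*}
and we conclude by Lemmas~\ref{int.lem} and~\ref{a0.lem}.
\end{proof}

\section{Commuting elements}

In this section, we bound the other terms of the weight spectral sequence
which contribute to $\beta(N)$.

\begin{propo}\label{bounds.prop}
For every $N$, we have
\[
E_2^{-2,5}(U)=0,\qquad \ell E_2^{-2,4}(U)\le m,\qquad
\ell E_3^{-3,6}(U)\le k+\binom{m+3}3.
\]
\end{propo}

\subsection{Residues}

We start with a lemma which reduces the problem to centralizers.

\begin{lem}\label{res.lem}
Let $p\ge0$ and $q\in\{2p,2p+1\}$, with $q\le6$.
\begin{enumerate}
\item[\rm(i)] If $W$ is smooth, restriction to a dense open subset is
injective on $E_2^{-p,q}(W)$.
\item[\rm(ii)] The restriction map $E_2^{-p,q}(U)\to E_2^{-p,q}(U_\Gamma)$
is injective.
\item[\rm(iii)] Let $H$ be a finite group, and assume $p\ge1$. If
$\alpha\in E_2^{-p,q}(U_H)$ is non-zero, there exists $g\in H$ such that
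$\partial_g\alpha\in E_2^{-p+1,q-2}(U_{Z_H(g)})$ is non-zero.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from (W2) by removing smooth strata one at a time,
since $q-2c<2p$ for $c\ge1$. By (T1), the universal $G$-torsor is induced
from a $\Gamma$-torsor over some dense open subset of $U$. Hence (i) implies
(ii).

Let us prove (iii). Compactify $U_H$ with a normal crossings boundary, and
remove the singular locus of the boundary. We call $W$ the resulting
variety. The compactification has $E_2^{-p,q}=0$, because $p\ge1$. Removing
a smooth stratum of codimension $c\ge2$ preserves this, because
$q-2c<2(p-1)$. Hence $E_2^{-p,q}(W)=0$. By (W2), the class $\alpha$ has a
non-zero residue along some component $Y$ of $W\setminus U_H$. By (i), this
residue is non-zero on every dense open subset of $Y$.

We apply (T2) to the henselization of $W$ at the generic point of $Y$, and
we spread out. This gives an \'etale map $W'\to W$, a function $t$ on $W'$,
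an element $g\in H$ and a $Z_H(g)$-torsor $E$ over $W'$, with the following
properties. The preimage $Y'$ of the boundary is the divisor of $t$, and it
maps isomorphically onto a dense open subset of $Y$. Over $W'\setminus Y'$,
the universal $H$-torsor is obtained by combining $t^*L(g)$ with $E$. By
naturality of residues, the residue of $\alpha$ along $Y'$ is
$(E|_{Y'})^*\partial_g\alpha$. Hence $\partial_g\alpha\ne0$.
\end{proof}

For any finite group $H$, the group $E_2^{0,1}(U_H)$ is the $H^1$ of a
smooth projective unirational variety. It is zero, since such a variety is
simply connected. Applying (ii) once and (iii) twice, we get
$E_2^{-2,5}(U)=0$.

Now let $s\in\{2,3\}$ and $\alpha\in E_2^{-s,2s}(U)$. For commuting elements
of finite order $g_1,\dots,g_s\in G$, we put
\[
f(g_1,\dots,g_s)=L(g_1,\dots,g_s)^*\alpha\ \in H^s(\Gm^s,\Lambda)=\Lambda.
\]
Up to sign, this is $\partial_{g_s}\cdots\partial_{g_1}\alpha$. So
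Lemma~\ref{res.lem} shows that the homomorphism $\alpha\mapsto f$ is
injective. The function $f$ has the following properties.
\begin{enumerate}
\item[(a)] It is invariant under conjugation, and changes sign when two
variables are exchanged.
\item[(b)] It is additive in each variable, provided all the elements
involved commute.
\item[(c)] It is unchanged if the $g_i$ are multiplied by elements of finite
order in a torus which centralizes all of them. In particular, $f$ vanishes
if the $g_i$ lie in a common torus.
\end{enumerate}
Property (a) is clear. For (b), pull $\alpha$ back to $\Gm^{s+1}$, and use
that $H^*(\Gm^{s+1},\Lambda)$ is an exterior algebra. Property (c) holds
because a torsor over $\Gm^s$ under a split torus is trivial, so that the
two $G$-torsors are isomorphic.

\subsection{Pairs and triples}

If $g,g'\in G$ commute, the commutator of their lifts to $\SL_2^P$ is an
element $[g,g']\in V^*$. We let $\bi,\bj\in\SL_2$ be standard generators of
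the quaternion group, with $\bi$ diagonal. For $x\in V^*$, we denote by
$\bj^x\in G$ the element with components $\bj^{x(p)}$, and we define $\bi^x$
in the same way. We let $\iota\in G$ be the element all of whose components
are $\bi$. Then $\iota$ and the $\bj^x$ commute with each other in $G$, and
$[\iota,\bj^x]=x$.

\begin{lem}\label{conj.lem}
Let $(g_i)$ and $(g_i')$ be commuting families of $s$ elements of finite
order in $G$, with $[g_i,g_j]=[g_i',g_j']$ for all $i,j$. After conjugating
both families, we have $g_i'=c_ih_ig_i$. Here $c_i\in Z$, and the $h_i$ are
elements of finite order in a torus which centralizes all the $g_j$.
\end{lem}

\begin{proof}
We argue in each factor $\SL_2$. Suppose two components anticommute. We may
conjugate them to $\bi$ and $\bj$. Any other component commutes with them up
to sign. So it lies in the quaternion group, and it is determined up to sign
by its commutators. In the remaining factors, all components commute, and we
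may assume they are diagonal. We take the product of the diagonal tori of
those factors.
\end{proof}

Assume first that $s=2$. If $c\in Z$, then $c$ and $g$ lie in a common
torus, so $f(c,g)=0$. By (a)--(c) and Lemma~\ref{conj.lem}, $f(g_1,g_2)$
depends only on $x=[g_1,g_2]$. It equals $f(\iota,\bj^x)$, which is additive
in $x$ by (b). Hence $\ell E_2^{-2,4}(U)\le m$.

From now on, $s=3$ and $\alpha$ belongs to $E_3^{-3,6}(U)$, which is the
kernel of $d_2$ on $E_2^{-3,6}(U)$. For $p\in P$, let $\varepsilon_p\in Z$
be the image of the element $-1$ of the $p$th factor.

\begin{claim}\label{centre.claim}
There exist elements $\lambda_p\in\Lambda$, killed by $2$, such that
$f(\varepsilon_p,g_2,g_3)=x(p)\lambda_p$, where $x=[g_2,g_3]$.
\end{claim}

Indeed, $f(c,c',g)=0$ for $c,c'\in Z$, by (c). As above, it follows that
$f(\varepsilon_p,g_2,g_3)$ depends only on $x$. It equals
$f(\varepsilon_p,\iota,\bj^x)$, so it is additive in $x$. If $x(p)=0$, then
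$\varepsilon_p$ lies in a torus which centralizes $\bi^x$ and $\bj^x$. In
that case, $f(\varepsilon_p,\bi^x,\bj^x)=f(1,\bi^x,\bj^x)=0$. An additive
function on $V^*$ which vanishes on the hyperplane $x(p)=0$ has the stated
form, and this proves the claim.

There are at most $2^k$ possibilities for the family $(\lambda_p)$. It
therefore remains to bound the subgroup of those $\alpha$ for which all the
$\lambda_p$ vanish. For such an $\alpha$, the function $f$ is unchanged when
a variable is multiplied by an element of $Z$. By Lemma~\ref{conj.lem},
\[
f(g_1,g_2,g_3)=F(x,y,z),\qquad
x=[g_2,g_3],\quad y=[g_1,g_3],\quad z=[g_1,g_2],
\]
for some function $F$.

Every $(x,y,z)\in(V^*)^3$ occurs. To see this, define $g_1$, $u$, $v$,
$a_x$ and $b_x$ in $G$ by giving their $p$-components:
\[
\begin{array}{c|ccccc}
(y(p),z(p))&g_1&u&v&a_x&b_x\\ \hline
(0,0)&1&1&\bj&\bi^{x(p)}&1\\
(1,0)&\bi&1&\bj&\bi^{x(p)}&1\\
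(0,1)&\bi&\bj&1&1&\bi^{x(p)}\\
(1,1)&\bi&\bj&\bj&1&\bi^{x(p)}
\end{array}
\]
One checks on each line that $(g_1,a_xu,b_xv)$ has commutators $(x,y,z)$.
Since $g_1^2\in Z$, property (b) gives $2F=0$. By (a), the function $F$ is
then symmetric.

\begin{claim}\label{affine.claim}
For fixed $y$ and $z$, the function $x\mapsto F(x,y,z)$ is affine.
\end{claim}

This is where we use that $d_2\alpha=0$. Let $T$ be the diagonal torus of
$G$, and let $H$ be the group generated by $T$, $u$ and $v$. It centralizes
$g_1$. By (W1) and (W3), the class $\partial_{g_1}\alpha$ lies in
$E_3^{-2,4}(U_H)$. This group equals $E_\infty^{-2,4}(U_H)$, which is a
quotient of $H^2(U_H,\Lambda)$. Hence there exists $c\in H^2(BH,\Lambda)$
with the following property: for commuting $g_2,g_3\in H$ of finite order,
$f(g_1,g_2,g_3)$ is the pull-back of $c$ under the corresponding
homomorphism $\Z^2\to H$.

The elements $u$ and $v$ commute. They define an action of $\Z^2$ on $T$ and
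a homomorphism $T\rtimes\Z^2\to H$, along which we pull back $c$. Each
cocycle $\zeta\in Z^1(\Z^2,T)$ defines a section
$s_\zeta:\Z^2\to T\rtimes\Z^2$. Let us show that $\zeta\mapsto s_\zeta^*c$
is affine.

Consider the four homomorphisms
\[
\mu,\ \pi_1,\ \pi_2,\ \pi_0:\ (T\times T)\rtimes\Z^2\to T\rtimes\Z^2
\]
induced by the product, the two projections and the trivial map. The class
$\mu^*c-\pi_1^*c-\pi_2^*c+\pi_0^*c$ vanishes on the fibre $B(T\times T)$.
As this fibre is simply connected, the class comes from the base $B\Z^2$. It
also vanishes on the zero section, so it is zero. Pulling it back along
$(\zeta,\zeta')$, we get
\[
s_{\zeta+\zeta'}^*c+s_0^*c=s_\zeta^*c+s_{\zeta'}^*c .
\]

Let $\zeta_x$ be the cocycle with values $a_x$ and $b_x$ on the basis of
$\Z^2$. The cocycle $\zeta_x+\zeta_{x'}$ corresponds to the pair
$(a_xa_{x'}u,\,b_xb_{x'}v)$. Together with $g_1$, this pair has commutators
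$(x+x',y,z)$. Hence
\[
F(x+x',y,z)+F(0,y,z)=F(x,y,z)+F(x',y,z),
\]
and the claim is proven.

Thus $F$ is symmetric, killed by $2$, and affine in each variable. It is
determined by its values on unordered triples, with repetitions allowed,
taken from the set made of $0$ and a basis of $V^*$. There are
$\binom{m+3}3$ such triples. Together with Claim~\ref{centre.claim}, this
gives the last bound of Proposition~\ref{bounds.prop}. \qed

\subsection{Proof of Proposition~\ref{key.prop}}

The integer $\beta(N)$ is the Euler characteristic of the row $q=4$ of the
weight spectral sequence of $U$. Hence
\[
\beta(N)=\ell E_2^{0,4}-\ell E_2^{-1,4}+\ell E_2^{-2,4}
\le\ell E_2^{0,4}+\ell E_2^{-2,4}.
\]
No differential starts from the position $(0,4)$. From $E_2$ on, the only
ones which reach it are $d_2$, from $E_2^{-2,5}$, and $d_3$, from
$E_3^{-3,6}$. Therefore
\[
\beta(N)\le\ell E_\infty^{0,4}+\ell E_2^{-2,5}+\ell E_3^{-3,6}+\ell E_2^{-2,4}.
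\]
By Propositions~\ref{pure.prop} and~\ref{bounds.prop}, for $N$ large the
right-hand side is at most
\[
(N-2)k+\frac{m(m+7)}2+k+\binom{m+3}3+m=Nk-\delta(m).
\]
This proves the proposition, and with it Theorem~\ref{main.thm}. \qed

\end{document}
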